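# Hermitian solutions of the Yang–Baxter equation, quantum groups and deformed Yangians

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a converse to the Drinfeld–Kohno theorem. Every invertible Hermitian matrix solution of the constant Yang–Baxter equation (YBE) is a twist of the monodromy of the Knizhnik–Zamolodchikov (KZ) equations of a Lie superalgebra. No deformation parameter, symmetry or restriction on the eigenvalues is assumed. The method also extends the Doplicher–Roberts theorem from compact groups to their $q$-deformations. Finally, we prove that every Hermitian regular rational solution of even type comes from a deformed Yangian.

## 1. Introduction

Quantum groups and Yangians were introduced about forty years ago as a source of solutions of YBE ([D2], [J]). Twisting enlarges the supply. In this way Stolin and Kulish [SK] obtained deformed Yangians and the rational solutions $(F^{21})^{-1}R(u)F$. Behind such constructions lies the problem of describing all solutions [KS]. In particular, one would like to know whether every solution comes from a Lie algebra by quantization and twisting.

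For formal deformations of enveloping algebras Drinfeld gave a positive answer ([D1], [D4]). A numerical matrix, however, has no parameter in which to expand, and the results known to us need strong additional hypotheses. They concern involutive solutions [LPW], Hecke solutions [G], symmetric categories [DR], categories with prescribed fusion rules ([KW], [TW]), or braid group representations close to the trivial one [K]. Here we answer the question for all Hermitian constant solutions, and for Hermitian regular rational solutions of even type.

All Hilbert spaces below are finite-dimensional, except in the proof of Lemma 3. The permutation of two factors is denoted by $P$.

**Definition.** A representation of the braid group $B_n$ on a Hilbert space is *Hermitian* if the generators $\sigma_i$ act by Hermitian operators. A *Hermitian solution* of YBE is an invertible operator $\sigma=\sigma^*$ on $V\otimes V$ such that
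$$\sigma^{12}\sigma^{23}\sigma^{12}=\sigma^{23}\sigma^{12}\sigma^{23}.$$
In terms of $R=P\sigma$, the condition $\sigma=\sigma^*$ reads $R^*=R^{21}$. Such a solution defines Hermitian representations $\rho_\sigma$ of $B_n$ on $V^{\otimes n}$.

**Definition.** Suppose that a family of operators on $V^{\otimes n}$ and a family on $W^{\otimes n}$ are given for every $n$, with the same labels. One is a *twist* of the other if, for every $n$, the correspondence between these operators extends to an isomorphism of the algebras they generate.

Conjugation by a Drinfeld twist $F$, as in [SK], has this property. Our definition also lets the multiplicities of irreducible constituents change. In other words, the forgetful functor may be replaced by another tensor functor. Example 1 shows that this is unavoidable. The new multiplicities will be given by a character formula.

**Definition.** A *Hermitian KZ system* is a unitary $S_n$-module $\Gamma$ with Hermitian operators $t^{ij}=t^{ji}$, $i\ne j$, such that
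$$wt^{ij}w^{-1}=t^{w(i)w(j)},\qquad [t^{ij},t^{kl}]=0,\qquad [t^{ij},t^{ik}+t^{jk}]=0$$
for $w\in S_n$ and distinct $i,j,k,l$. It defines the flat equivariant connection
$$dG=\frac1{\pi i}\sum_{i<j}t^{ij}\,d\log(z_i-z_j)\;G \tag{1}$$
on $Y_n=\{z\in\mathbb C^n: z_i\neq z_j\}$.

For Hermitian $x,y$ consider also the equation
$$G'(z)=\frac1{\pi i}\Big(\frac xz+\frac y{z-1}\Big)G(z). \tag{2}$$
The residues have imaginary eigenvalues, so there are no resonances. Let $G_0\sim z^{x/\pi i}$ and $G_1\sim(1-z)^{y/\pi i}$ be the solutions normalized at $0$ and $1$. The associator $\Phi(x,y)=G_1^{-1}G_0$ is unitary.

A bracketing $b$ of the word $12\dots n$ is a binary tree. Each of its vertices joins two adjacent blocks $A,B$, and we put $t^{AB}=\sum_{i\in A,\,j\in B}t^{ij}$. On the chamber $z_1<\dots<z_n$ there is a unique solution of (1) with
$$G_b\sim\prod_{(A,B)}(z_B-z_A)^{t^{AB}/\pi i}$$
in the asymptotic zone of $b$. Here $z_A$ is any point of the block $A$. This solution is unitary. Let $H$ be the space of $\Gamma$-valued solutions on the chamber, with the monodromy action of $B_n$. Define the unitary map $e_b:\Gamma\to H$ by $e_b\xi=G_b\xi$.

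**Theorem 1** ([D3]; see [NT] for the non-formal setting).

1) If $b'$ is obtained from $b$ by replacing $(AB)C$ with $A(BC)$, then $e_{b'}^{-1}e_b=\Phi(t^{AB},t^{BC})$.

2) Let $b'$ be obtained from $b$ by exchanging the blocks $A,B$ at a vertex and renumbering. Let $\sigma_{A,B}$ be the positive braid exchanging these blocks, and $w$ its image in $S_n$. Then $\sigma_{A,B}\,e_b=e_{b'}\,w\exp(t^{AB})$.

In particular, the monodromy of a Hermitian KZ system is a Hermitian representation.

Our $C^*$-tensor categories have finite-dimensional morphism spaces, direct sums, unitary associators and $\operatorname{End}(\mathbf 1)=\mathbb C$. Duals are not assumed. A braiding is *Hermitian* if $\sigma_{X,Y}^*=\sigma_{Y,X}$. Symmetries are always unitary.

Let $\mathcal S$ be such a category, with associator $a$ and symmetry $s$. An *infinitesimal braiding* is a natural Hermitian endomorphism $t_{X,Y}$ of $X\otimes Y$ which commutes with $s$ and satisfies $t_{X,Y\otimes Z}=t^{12}+t^{13}$. The *Drinfeld category* $\mathcal S_t$ is obtained by replacing $a$ with $a\,\Phi(t^{12},t^{23})$ and $s$ with the Hermitian braiding $s\exp(t)$.

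If $\mathcal S$ is the representation category of a compact connected Lie group and $t$ is a Casimir element, then $\mathcal S_t$ is the representation category of the Drinfeld–Jimbo deformation ([KL], [NT]). There is one parameter $q>0$ for each simple factor. The central part $t_0$ of $t$ multiplies the R-matrix by $\exp(t_0)$.

**Theorem 2** ([DR]). A symmetric $C^*$-tensor category with duals and subobjects is equivalent to $\operatorname{Rep}(K,\varepsilon)$. This is the category of unitary representations of a compact group $K$, with the permutation of superspaces for the grading given by a central element $\varepsilon$, $\varepsilon^2=1$.

We shall invert Drinfeld's construction by solving a Riemann–Hilbert problem. In one variable, the fact that positivity forces the partial indices to vanish is classical [GK]. Boalch [B] used a Hermitian Riemann–Hilbert correspondence to linearize Poisson–Lie groups. The new step is to carry the positivity argument over to configuration spaces.

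## 2. Hermitian representations of braid groups

**Lemma 1.** Every single-valued solution of (1) or (2) is constant.

**Proof.** Near a generic point of a singular divisor $\zeta=0$, a solution has the form $h\,\zeta^{t/\pi i}\xi$, with $h$ holomorphic and invertible and $t$ Hermitian. If it is single-valued, then $e^{2t}\xi=\xi$. Hence $t\xi=0$ and the solution is holomorphic there. For (2) this applies at $0,1,\infty$, and we are done.

For (1) it shows that the solution $f$ is entire. Moreover $f(cz)=c^{T/\pi i}f(z)$, where $T=\sum_{i<j}t^{ij}$. Single-valuedness in $c$ gives $Tf=0$, so $f(cz)=f(z)$. Now let $c\to0$. ∎

The operators from one Hermitian system to another form a Hermitian system for the Hilbert–Schmidt product. So Lemma 1 shows that every morphism between the corresponding local systems is a constant operator intertwining the residues.

**Lemma 2.** For Hermitian $x,y$ there is at most one unitary $a$ such that
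$$a\,\Phi(x,a^{-1}ya)=1. \tag{3}$$
If it exists, it lies in the unital algebra generated by $x$ and $y$.

**Proof.** Take equation (2) for the pair $x,\ a^{-1}ya$. By (3), the monodromies of $G_0$ around $0$ and $1$ are $e^{2x}$ and $e^{2y}$. If $\tilde a$ is a second solution of (3), then $\tilde G_0G_0^{-1}$ is single-valued, hence constant. It tends to $1$ at $0$. So the two differential equations coincide, and (3) gives $\tilde a=a$.

By uniqueness, $a$ commutes with every unitary that commutes with $x$ and $y$. The double commutant theorem gives the last claim. ∎

**Theorem 3.** Every Hermitian representation of $B_n$ is unitarily equivalent to the monodromy of a Hermitian KZ system. The intertwiners between the monodromy representations of two such systems are exactly the constant operators intertwining $S_n$ and all $t^{ij}$.

**Proof.** The second statement follows from Lemma 1. For $n=2$ the first is the polar decomposition. Let $n\ge3$, and let $H$ be a Hermitian representation of dimension $m$.

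1) *The pairing.* The representation defines an $S_n$-equivariant flat bundle $\mathcal H$ on $Y_n$, identified with $H$ over the chamber. Complex conjugation acts on $B_n$ by the automorphism $\beta\mapsto\bar\beta$ with $\bar\sigma_i=\sigma_i^{-1}$. Since the $\sigma_i$ are Hermitian, $\langle\beta\xi,\bar\beta\eta\rangle=\langle\xi,\eta\rangle$. Hence the inner product extends to a flat $S_n$-invariant sesquilinear pairing
$$\mathcal H_z\times\mathcal H_{\bar z}\to\mathbb C.$$
It is positive definite at every real point, because $S_n$ permutes the real chambers transitively.

The half twist on any set of consecutive strands is unchanged when its word is reversed. It therefore acts by a Hermitian operator, and the corresponding full twist acts by a positive one.

The full twist on all $n$ strands is central. We may treat its eigenspaces separately. Multiplying all $\sigma_i$ by $c>0$ amounts to adding $\log c$ to all $t^{ij}$, so we may assume that this full twist acts by $1$. Then $\mathcal H$ and the pairing descend to the quotient of $Y_n$ by translations and complex dilations. This quotient is the complement of the hyperplanes $z_i=z_j$ in $\mathbb P^{n-2}$.

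2) *The extension.* If $n=3$, put $S=\mathbb P^1$, and let $D$ consist of the three singular points.

If $n\geq4$, choose a generic plane in $\mathbb P^{n-2}$ defined over $\mathbb R$. It meets the hyperplanes in real lines, which cross in double and triple points. Let $S$ be its blow-up at the triple points. Let $D=\bigcup D_k$ be the union of the transforms of the lines and the exceptional curves. This is a divisor with normal crossings, and $S$ and all $D_k$ are defined over $\mathbb R$.

The monodromy around $D_k$ is conjugate to $\sigma_1^2$ or to $(\sigma_1\sigma_2\sigma_1)^2$. So it equals $e^{2t_k}$, where $t_k$ is diagonalizable with real eigenvalues. Let $E$ be Deligne's extension [De] of $\mathcal H$ to $S$ with residues $-t_k/\pi i$. Near a point where $D$ is given by $\prod\zeta_k=0$, it is generated by the sections
$$\prod\zeta_k^{-t_k/\pi i}\,\xi,\qquad \xi\ \text{flat}.$$
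The factor in front of $\xi$ and its inverse are bounded as long as the $\arg\zeta_k$ are bounded.

3) *A nonzero global section of $E$ vanishes nowhere.* Let $\xi,\eta\in\Gamma:=H^0(S,E)$. The function $\langle\xi(z),\eta(\bar z)\rangle$ is holomorphic outside $D$, and it is bounded near $D$ by 2). Hence it is a constant, which we denote by $(\xi,\eta)$. The real points are Zariski dense and the pairing is positive there. So $(\ ,\ )$ is an inner product on $\Gamma$.

Suppose that $\xi$ vanishes at some $z_0\in S$, possibly on $D$. Letting $z\to z_0$ with bounded arguments gives $(\xi,\xi)=0$, so $\xi=0$.

Thus $\Gamma$ embeds in every fibre of $E$, and $E$ is trivial as soon as $\dim\Gamma\ge m$. The same reasoning applies to the restriction of $E$ to a generic real line.

4) *$E$ is trivial.* The Chern classes of a bundle with a logarithmic connection are given by its residues ([EV], Appendix B):
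$$c_1(E)=\frac1{\pi i}\sum_k\operatorname{tr}(t_k)[D_k],\qquad \operatorname{ch}_2(E)=-\frac1{2\pi^2}\sum_{k,l}\operatorname{tr}(t_kt_l)\,D_k\cdot D_l .$$
For $k\ne l$ the product $t_kt_l$ is taken at the point of intersection.

The class $c_1(E)$ is both real and imaginary, so it vanishes. By Riemann–Roch, $E$ has at least $m$ independent sections on a line. This settles the case $n=3$. For $n\geq4$ it shows that $E$ is trivial on every generic real line.

Let $n\ge4$ and fix $k$. Take a tubular neighbourhood of $D_k\cong\mathbb P^1$ and remove $D$. In its fundamental group the loop $\gamma_k$ around $D_k$ is central, and
$$\gamma_k^{D_k\cdot D_k}\prod_l\gamma_l=1,$$
where the $\gamma_l$ are loops around the other components meeting $D_k$ (see [M]). Restrict this relation to the eigenspace $H_\lambda$ of $t_k$, take determinants, and take real logarithms. We get
$$\sum_l (D_k\cdot D_l)\operatorname{tr}(t_l|H_\lambda)=0,$$
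where the sum includes $l=k$. Multiplying by $\lambda$ and summing over $\lambda$ and $k$ gives $\operatorname{ch}_2(E)=0$. Riemann–Roch now gives $\chi(E)=m$.

By Serre duality, $H^2(E)$ is dual to $H^0(E^\vee\otimes K_S)$. On a generic real line $E^\vee\otimes K_S\cong\mathcal O(-3)^m$. These lines are Zariski dense, so $H^2(E)=0$. Therefore $\dim\Gamma\ge m$, and $E=\Gamma\otimes\mathcal O_S$.

5) *The KZ system.* In this trivialization the connection is given by a matrix of global logarithmic forms. Such a form is determined by its residues along the divisors $z_i=z_j$, and these are constants with sum zero. So the connection is the restriction of (1), for some $t^{ij}\in\operatorname{End}\Gamma$ with $\sum t^{ij}=0$.

Residues commute at the crossings of $D$. This gives $[t^{ij},t^{kl}]=0$ and $[t^{ij},t^{ij}+t^{ik}+t^{jk}]=0$. For $n=3$ the required relation follows from $\sum t^{ij}=0$.

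Evaluation $\Gamma\to\mathcal H_z$ at a real point is unitary, and so is parallel transport along real paths. Hence the connection form is anti-Hermitian on real tangent vectors. Taking residues, we see that the $t^{ij}$ are Hermitian.

By Zariski's theorem, the fundamental group of a generic plane section surjects onto that of the complement of the hyperplanes. So the isomorphism between $\mathcal H$ and the local system (1) extends to $Y_n$. The pairing of 1) and the constant pairing $(\ ,\ )$ are both flat. They agree on the plane, hence everywhere.

Finally, each $w\in S_n$ gives an isomorphism between the local systems with residues $t^{ij}$ and $t^{w(i)w(j)}$. It is constant by Lemma 1, whose proof does not use equivariance. It is unitary because it preserves the pairing. This completes the proof. ∎

## 3. Constant solutions and quantum groups

**Theorem 4.** Every $C^*$-tensor category $\mathcal C$ with a Hermitian braiding is the Drinfeld category $\mathcal S_t$ of a symmetric $C^*$-tensor category $\mathcal S$ with an infinitesimal braiding $t$.

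**Proof.** We may assume that $\mathcal C$ is strict. The category $\mathcal S$ will have the same objects, morphisms and tensor product. Write the polar decomposition
$$\sigma_{X,Y}=s_{X,Y}\exp(t_{X,Y}).$$
Both $s$ and $t$ are natural. Since $\sigma$ is Hermitian, $s_{Y,X}s_{X,Y}=1$ and $t$ commutes with $s$.

Fix an object $X$ and a faithful $*$-representation $H$ of $\operatorname{End}(X^{\otimes n})$. By Theorem 3, $H$ is the monodromy of a Hermitian KZ system $\Gamma$. Compare polar decompositions in part 2) of Theorem 1. Omitting identity factors, we obtain
$$e_b\,t^{AB}e_b^{-1}=t_{X_A,X_B},\qquad e_{b'}\,w\,e_b^{-1}=s_{X_A,X_B}, \tag{4}$$
where $X_A=X^{\otimes|A|}$.

Now let $b'$ be obtained from $b$ by replacing $(AB)C$ with $A(BC)$. By (4) and part 1) of Theorem 1,
$$a=e_{b'}e_b^{-1}\ \text{ solves (3) for }\ x=t_{X_A,X_B},\quad y=t_{X_B,X_C}. \tag{5}$$

Take $n=3$ and $X=X_1\oplus X_2\oplus X_3$. By Lemma 2, the solution (5) is a morphism of $\mathcal C$ and commutes with $\operatorname{End}(X)^{\otimes3}$. Restricting it to $X_1\otimes X_2\otimes X_3$, we obtain a unitary morphism $a_{X_1,X_2,X_3}$. It is the unique solution of (3) for $x=t_{X_1,X_2}\otimes1$ and $y=1\otimes t_{X_2,X_3}$.

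The same commutation property, applied to larger direct sums, shows that $a$ is natural. It equals $1$ if one of the objects is the unit. We take $a$ as the associator of $\mathcal S$.

It remains to check the pentagon, the hexagons and the additivity of $t$. By naturality we may assume that all objects involved equal $X$. Identify each bracketed power of $X$ with $\Gamma$ by means of $e_b$. By (5) and Lemma 2, every associator becomes the identity. By (4), every $s$ becomes the corresponding permutation, and $t_{X_A,X_B}$ becomes $t^{AB}$. All the required identities hold in $\Gamma$.

Finally, (3) says that $a\,\Phi(t^{12},t^{23})$ is the original associator of $\mathcal C$, and $s\exp(t)$ is the original braiding. Thus $\mathcal S_t=\mathcal C$. ∎

**Corollary 1.** Let $\mathcal C$ be a $C^*$-tensor category with duals and subobjects, generated by one object, and equipped with a Hermitian braiding. Then
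$$\mathcal C\simeq\operatorname{Rep}(K,\varepsilon)_t$$
for a compact Lie group $K$, with Lie algebra $\mathfrak k$, and an element $t\in(S^2\mathfrak k)^K$.

**Proof.** We first show that $\mathcal S$ has duals, by a growth argument of the kind used in [EP]. Let $X$ be simple, let $\bar X$ be its dual in $\mathcal C$, and let $\iota:\mathbf 1\to X\otimes\bar X$ be an isometry. In $\mathcal S$, the two zigzag compositions of $\iota$ and $(s\iota)^*$ are scalars. Composing them with $(s\iota)^*$ shows that they are equal.

Suppose that this scalar is zero. Consider the $n!$ isometries $\mathbf 1\to X^{\otimes n}\otimes\bar X^{\otimes n}$ obtained from $\iota^{\otimes n}$ by permutations. The inner product of two different ones contains a zigzag, so they are orthogonal. But this morphism space is the same as in $\mathcal C$, where its dimension is at most $d(X)^{2n}$, with $d(X)$ the intrinsic dimension. This is a contradiction for large $n$. So $\bar X$ is dual to $X$ in $\mathcal S$.

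By Theorem 2, $\mathcal S\simeq\operatorname{Rep}(K,\varepsilon)$. The group $K$ has a faithful representation, so it is a Lie group. A natural endomorphism of the forgetful functor which is additive on tensor products is an element of $\mathfrak k_{\mathbb C}$. Applying this in each variable gives $t\in\mathfrak k_{\mathbb C}^{\otimes2}$. This tensor is invariant and symmetric. It is real because it is Hermitian. ∎

The category generated by a matrix solution need not have duals. The next lemma removes this difficulty. The operator $\theta$ in its proof is familiar from Okounkov's proof of Thoma's theorem [O] and from [LPW].

**Lemma 3.** Let $V$ be an object of a symmetric $C^*$-tensor category, and put $A_n=\operatorname{End}(V^{\otimes n})$. Suppose that the $A_n$ have faithful $*$-representations of dimensions $N^n$ whose traces satisfy $\operatorname{Tr}(x\otimes y)=\operatorname{Tr}x\operatorname{Tr}y$. Then there exist a Hilbert superspace $W$, an even positive invertible operator $Q$ on $W$, and injective $*$-homomorphisms $\pi_n$ from $A_n$ to the even operators on $W^{\otimes n}$, such that:

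1) the $\pi_n$ respect tensor products and take the symmetry to the permutation of superspaces;

2) $Q^{\otimes n}$ commutes with $\pi_n(A_n)$, and $\operatorname{Tr}x=\operatorname{Tr}(Q^{\otimes n}\pi_n(x))$.

**Proof.** We may assume that the category is strict. The normalized traces define a faithful tracial state $\tau$ on $\bigcup A_n$. Let $M$ be the von Neumann algebra generated in its GNS representation. Let $\varphi$ be the endomorphism of $M$ extending $x\mapsto1\otimes x$, and let $s_i\in M$ be the elementary transpositions. Denote by $M_n$ the commutant in $M$ of all $s_i$ with $i>n$, and by $E_n$ the trace-preserving expectation onto $M_n$.

(a) Let $x\in A_m$, $m>n$. Conjugate $x$ by permutations which fix $1,\dots,n$ and move $n+1,\dots,m$ to the $j$-th of a sequence of disjoint blocks. Call the results $x_j$. The numbers $\tau(x_i^*x_j)$, $i\ne j$, are all equal, so the $x_j$ converge weakly. The limit commutes with $\varphi^n(M)$, and hence lies in $M_n$. Since $E_n(x_j)=E_n(x)$, the limit is $E_n(x)$.

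It follows that $M_n$ commutes with $\varphi^n(M)$ and that $E_{n+1}\varphi=\varphi E_n$. Multiplicativity of $\tau$ gives $M_0=\mathbb C$. Further, $\varphi(x)=\lim_k s_1\cdots s_k\,x\,s_k\cdots s_1$, so
$$\varphi(x)=s_1\cdots s_n\,x\,s_n\cdots s_1\qquad\text{for }x\in M_n.$$
Hence the algebras $M_n\supset A_n$, with $x\otimes y=x\varphi^n(y)$ for $x\in M_n$, form a larger symmetric category.

(b) Put $\theta=E_1(s_1)$. This is a Hermitian element of $M_1$. Let $w$ be the permutation exchanging the first two blocks of length $k$. Applying the expectations one at a time, we find
$$\tau(s_1\cdots s_{k-1})=\tau(\theta^{k-1}),\qquad E_k(w)=\theta^{\otimes k}.$$
For $y\in M_k$ we have
$$yE_k(w)=E_k(w\varphi^k(y))=E_k(\varphi^k(y)w)=E_k(w)y.$$
So $\theta^{\otimes k}$ is central in $M_k$.

The restriction of $\tau$ to $S_\infty$ is a multiplicative character. By Thoma's theorem ([T], [VK]), its value on a $k$-cycle, $k\geq2$, is $\sum\alpha_i^k-\sum(-\beta_j)^k$. Here $\alpha_i,\beta_j>0$ and $\gamma=1-\sum\alpha_i-\sum\beta_j\ge0$. Moreover, if $\gamma>0$ or there are infinitely many parameters, then every irreducible character of every $S_n$ occurs in $\tau$.

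The latter is impossible, because $S_n$ has irreducible representations of dimension greater than $N^n$ for large $n$. So the spectral measure of $\theta$ is the finite sum $\sum\alpha_i\delta_{\alpha_i}+\sum\beta_j\delta_{-\beta_j}$. In particular, $\theta$ is invertible.

(c) The operator $\varepsilon=\operatorname{sign}\theta$ defines a $\mathbb Z/2$-grading, which all morphisms preserve by (b). Multiply the symmetry by the corresponding Koszul sign. The new symmetry $s'$ satisfies $E_1(s'_1)=|\theta|$. Define partial traces $M_{n+k}\to M_n$ by
$$x\mapsto E_n\big(x\,(1\otimes(|\theta|^{-1})^{\otimes k})\big).$$
By (a) and (b), they are faithful, positive and $M_n$-bilinear. They are cyclic in the traced factors and compatible with iteration and with tensoring on the left. The partial trace of $s'_1$ is $1$. These are the axioms of a traced symmetric category.

Let $p\in M_k$ be a nonzero projection of full trace $d$. The antisymmetrizer on $p^{\otimes l}$ has trace $\binom dl$, which must be non-negative for all $l$. So $d$ is a positive integer. This bounds the number of mutually orthogonal nonzero projections in $M_k$. Hence $M_k$ is finite-dimensional.

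By [JSV], a traced symmetric category embeds fully, preserving traces, in a symmetric category with duals. There a morphism $V^{m}\otimes\bar V^{k}\to V^{m'}\otimes\bar V^{k'}$ is by definition a morphism $f:V^{m+k'}\to V^{m'+k}$. The involution extends, and $f^*f$ has the same full trace in the two categories. So the new category has a faithful positive trace, and is a $C^*$-category.

Adjoin sums and subobjects and apply Theorem 2. We obtain a faithful unitary tensor functor $\pi$ to Hilbert spaces. Since all traces of projections are positive, it takes $s'$ to the ordinary permutation, and it preserves traces. Put $W=\pi(V)$, graded by $\pi(\varepsilon)$, and $Q=N\pi(|\theta|)$. ∎

We can now prove the main theorem. Let $\mathfrak g\subset\mathfrak{gl}(W)$ be a Lie superalgebra with a non-degenerate even invariant supersymmetric form, whose Casimir element $c_2$ is Hermitian on $W\otimes W$. Then $t^{ij}=c_2^{ij}$ is a Hermitian KZ system on $W^{\otimes n}$. We denote by $\rho_{\mathfrak g}$ its monodromy, transported to $W^{\otimes n}$ by $e_b$ for $b=((12)3)\cdots$.

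**Theorem 5.** Let $\sigma$ be any Hermitian solution of YBE. Then there exist $W$ and $\mathfrak g=\mathfrak g^*$ as above, and an even positive invertible operator $Q$ on $W$ with $[Q\otimes Q,c_2]=0$, such that:

1) $\rho_\sigma$ is a twist of $\rho_{\mathfrak g}$;

2) for every $n$ and every $\beta\in B_n$,
$$\operatorname{Tr}\rho_\sigma(\beta)=\operatorname{Tr}\big(Q^{\otimes n}\rho_{\mathfrak g}(\beta)\big);$$

3) if $W$ is purely even, then $\mathfrak g$ is a reductive Lie algebra, and $\sigma$ is a twist of the solution given by the universal R-matrix of $U_q(\mathfrak g)$ on $W$, with $q>0$ on each simple ideal.

**Proof.** Let $A_n\subset\operatorname{End}(V^{\otimes n})$ be generated by the $\sigma^{i,i+1}$. It is closed under $*$. Take these algebras as the endomorphisms of the objects $V^{\otimes n}$, with no morphisms between different powers, and adjoin direct sums. By YBE, $\sigma$ extends to a Hermitian braiding of this category.

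Theorem 4 gives $\mathcal S$ and $t$. The associators of $\mathcal S$ lie in the $A_n$, so the trace on $V^{\otimes n}$ does not depend on the bracketing and remains multiplicative. Lemma 3 gives $W$, $Q$ and $\pi_n$.

Put $c_2=\pi_2(t_{V,V})$. It is even, Hermitian and supersymmetric, and
$$[c_2^{12},c_2^{13}+c_2^{23}]=0.$$
Let $\mathfrak g$ be the smallest subspace with $c_2\in\mathfrak g\otimes\mathfrak g$. It is closed under $*$. The identity says that $c_2$ commutes with $x\otimes1+1\otimes x$ for all $x\in\mathfrak g$. Reducing the first factor modulo $\mathfrak g$ gives $[x,\mathfrak g]\subset\mathfrak g$. So $\mathfrak g$ is a Lie superalgebra, and $c_2$ is the Casimir element of an invariant form.

In $\mathcal S_t$, with the left bracketing, the $i$-th generator acts by
$$\Phi_i^{-1}\,s_i\exp(t^{i,i+1})\,\Phi_i,\qquad \Phi_i=\Phi(t^{1i}+\dots+t^{i-1,i},\,t^{i,i+1}).$$
By Theorem 1, the same formula gives $\rho_{\mathfrak g}(\sigma_i)$. Hence $\pi_n\rho_\sigma=\rho_{\mathfrak g}$, which proves 1) and 2).

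A Lie algebra of operators closed under $*$ is reductive. So 3) follows from the result of [KL], [NT] quoted in Section 1. ∎

Thus every Hermitian solution comes, by quantization and twisting, from a rational solution $c_2/u$ of the classical YBE. The data $(W,c_2,Q)$ determine all the representations $\rho_\sigma$ up to unitary equivalence.

**Corollary 2.** For any Hermitian solution, the number of inequivalent irreducible $B_n$-modules in $V^{\otimes n}$ is bounded by a polynomial in $n$.

**Proof.** These modules are the constituents of $\rho_{\mathfrak g}$. By Theorem 3, the commutant of $\rho_{\mathfrak g}$ lies in the commutant of $S_n$. The latter is the $n$-th supersymmetric power of $\operatorname{End}W$, whose dimension grows polynomially. ∎

**Example 1.** Let $V=\mathbb C^N$, $N=q+q^{-1}>2$, and let $p$ be the orthogonal projection onto $\sum e_i\otimes e_i$. Then $\sigma=q-Np$ is a Hermitian solution. Here
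$$W=\mathbb C^2,\qquad \mathfrak g=\mathfrak{gl}(2),\qquad c_2=(\log q)P,\qquad Q=\operatorname{diag}(q,q^{-1}).$$
For instance, $\operatorname{Tr}\sigma=qN^2-N=q(q^2+1+q^{-2})-q^{-1}$. So a twist may change the dimension, and $Q$ cannot be omitted.

## 4. Rational solutions and deformed Yangians

Now we turn to solutions with a spectral parameter.

**Definition.** A *Hermitian regular rational solution* is a rational function $\check R(u)$ with values in $\operatorname{End}(V\otimes V)$, Hermitian for real $u$, such that $\check R(0)=1$, $\check R(u)\check R(-u)=1$ and
$$\check R^{12}(u)\check R^{23}(u+v)\check R^{12}(v)=\check R^{23}(v)\check R^{12}(u+v)\check R^{23}(u).$$

Such a function is unitary on the imaginary axis. So $\sigma=\check R(\infty)$ exists, and it is a Hermitian involution satisfying YBE. We say that $\check R$ is of *even type* if the antisymmetrizer defined by $\sigma$ vanishes on $V^{\otimes n}$ for large $n$. This holds, for example, when $\sigma$ is a twist of $P$.

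Let $\mathfrak g$ be a semisimple Lie algebra with a non-degenerate invariant form and Casimir element $c_2$. Let $\hat Y$ be generated by $U(\mathfrak g)$ and elements $J(x)$, linear in $x\in\mathfrak g$, subject only to $[x,J(y)]=J([x,y])$. Filter it by the degree in $J$. The elements of $\mathfrak g$ are primitive and are fixed by the shifts $T_u$, while
$$\Delta J(x)=J(x)\otimes1+1\otimes J(x)+\tfrac12[x\otimes1,c_2],\qquad T_uJ(x)=J(x)+ux.$$
Put $\Delta_u=(T_u\otimes1)\Delta$ and $\Delta'_u=(T_u\otimes1)\Delta'$, where $\Delta'$ is the opposite comultiplication. The Yangian $Y(\mathfrak g)$ is the tensor product of the Yangians of the simple ideals.

**Theorem 6** ([D2]; see also [CP], [GRW]).

1) For simple $\mathfrak g$, the Yangian is the quotient of $\hat Y$ by a $\mathfrak g$-module $\mathcal D$ of relations, whose leading terms are Lie polynomials of degree $k$ in $J$. If $\mathfrak g\neq\mathfrak{sl}(2)$, then $k=2$ and $\mathcal D\cong\ker(\Lambda^2\mathfrak g\to\mathfrak g)$. If $\mathfrak g=\mathfrak{sl}(2)$, then $k=3$ and $\mathcal D$ is irreducible of dimension $5$. The quotient map is injective in degrees less than $k$, and $\Delta$ and $T_u$ descend to the quotient.

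2) Let $W_a$ be finitely many inequivalent irreducible finite-dimensional $Y(\mathfrak g)$-modules. For generic $u$, the modules $W_a\otimes W_b$ with the action $\Delta_u$ are irreducible and pairwise inequivalent. There are rational operators $R_{ab}(u)=1+(c_2+\mathrm{const})/u+\cdots$ intertwining $\Delta_u$ with $\Delta'_u$. They are scalar multiples of the images of the universal R-matrix, and they satisfy YBE.

The relation between Yangians and solutions of the form $1+c_2/u+\cdots$ for a given simple Lie algebra goes back to [D2]. In the next theorem neither a Lie algebra nor this form of the expansion is assumed.

**Theorem 7.** Let $\check R(u)$ be a Hermitian regular rational solution of even type. Then there exist a semisimple Lie algebra $\mathfrak g$ (possibly zero) and an irreducible finite-dimensional $Y(\mathfrak g)$-module $W$ such that $\check R(u)$ is a twist of $PR(u)$. Here $R(u)$ is, up to a scalar factor, the image of the universal R-matrix on $W\otimes W$.

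**Proof.** 1) *Removing the twist.* Letting $v\to\infty$ in YBE gives
$$\check R^{12}(u)\sigma^{23}\sigma^{12}=\sigma^{23}\sigma^{12}\check R^{23}(u).$$
So the algebras generated by all values of the $\check R^{i,i+1}(u)$ form a symmetric $C^*$-tensor category with symmetry $\sigma$. Apply Lemma 3. The superspace $W$ is purely even, since a high antisymmetrizer vanishes.

Put $R(u)=P\pi_2(\check R(u))$. Then $R(0)=P$, $R(\infty)=1$, and
$$R^{12}(u)R^{13}(u+v)R^{23}(v)=R^{23}(v)R^{13}(u+v)R^{12}(u), \tag{6}$$
$$R(u)R^{21}(-u)=1,\qquad R(u)^*=R^{21}(u)\quad(u\in\mathbb R). \tag{7}$$
Write
$$R(u)=1+\frac ru+\frac{\frac12r^2+\kappa}{u^2}+\cdots.$$
By (7), $r=r^{21}=r^*$ and $\kappa^*=\kappa^{21}=-\kappa$.

2) *The Lie algebra.* Expand (6) at $v=\infty$. The coefficient of $v^{-1}$ says that $R^{12}(u)$ commutes with $r^{13}+r^{23}$. Using this, the coefficient of $v^{-2}$ becomes
$$R^{12}(u)\big(ur^{13}-\kappa^{13}-\kappa^{23}-\tfrac12[r^{13},r^{23}]\big)=\big(ur^{13}-\kappa^{13}-\kappa^{23}+\tfrac12[r^{13},r^{23}]\big)R^{12}(u). \tag{8}$$

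As in Theorem 5, the tensor factors of $r$ span a reductive Lie algebra, for which $r$ is a Casimir element. Let $\mathfrak g$ be its semisimple part. Then $r=c_2+r_0$, where $r_0$ lies in the tensor square of the centre.

For $x\in\mathfrak g$ there is a unique functional $\xi_x=\operatorname{Tr}(\tilde x\,\cdot)$, with $\tilde x\in\mathfrak g$, such that $(1\otimes\xi_x)r=x$. Put $J(x)=-(1\otimes\xi_x)\kappa$. Since $\kappa$ is $\mathfrak g$-invariant, this defines an action of $\hat Y$ on $W$. Its image is closed under $*$. Applying $\xi_x$ to the third factor of (8), we obtain
$$R(u)\Delta_u(y)=\Delta'_u(y)R(u),\qquad y\in\hat Y. \tag{9}$$

3) *The Yangian relations hold.* Let $d\in\mathcal D$ be a relation for one simple ideal. The elements $\Delta d-d\otimes1-1\otimes d$ and $T_ud-d$ have degree less than $k$ and vanish in the quotient. By part 1) of Theorem 6 they are zero. So $d$ is primitive and shift invariant. The same is true of $d=[J(x),J(y)]$ for $x,y$ in different simple ideals.

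By (9), $R(u)$ commutes with $d\otimes1+1\otimes d$, and hence so does $r$. Therefore the image of $d$ normalizes $\mathfrak g$. The normalizer of $\mathfrak g$ in $\mathfrak{gl}(W)$ is the sum of $\mathfrak g$ and its centralizer. As a $\mathfrak g$-module it contains only trivial summands and ideals of $\mathfrak g$. The modules of relations contain no such summands, so they act by zero. Thus $W$ is a $Y(\mathfrak g)$-module.

4) *Factorization of $R$.* The module $W$ is semisimple, because the image of $Y(\mathfrak g)$ is closed under $*$. Write $W=\bigoplus W_a\otimes N_a$, and let $C=\bigoplus\operatorname{End}N_a$ be the commutant. By (9) and part 2) of Theorem 6,
$$R(u)=\bigoplus_{a,b}R_{ab}(u)\otimes Z_{ab}(u).$$

Rescale the factors near $u=\infty$ so that $Z_{ab}(\infty)=1$ and $\det Z_{ab}=1$. This makes the factorization unique. Therefore $Z=\bigoplus1\otimes Z_{ab}$, which takes values in $C\otimes C$, satisfies (7). It also satisfies (6), since $R$ and the $R_{ab}$ do.

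The coefficient $Z_1$ of $u^{-1}$ in $Z$ differs from $r_0$ by scalars on the blocks. It follows that $[Z_1^{13},Z_1^{23}]=0$.

Suppose that $x\in C$ and that $x\otimes1$ commutes with $Z(u)$. Then it commutes with $R(u)$ for all $u$, and in particular with $R(0)=P$. Hence $x$ is a scalar.

5) *$Z=1$.* Suppose instead that $Z=1+Z_lu^{-l}+\cdots$ with $Z_l\ne0$. By (7), $Z_l^*=\pm Z_l$. So the space of operators $x=(1\otimes\xi)Z_l$, where $\xi$ is a linear functional, is spanned by Hermitian operators. Fix such a Hermitian $x$.

Take the coefficients of $v^{-l}$ and $v^{-l-1}$ in equation (6) for $Z$, and apply $\xi$ to the third factor. They show that $Z(u)$ commutes with
$$x\otimes1+1\otimes x\qquad\text{and}\qquad lu\,x\otimes1-y\otimes1-1\otimes y.$$
Here $y=(1\otimes\xi)Z_{l+1}$ if $l\ge2$, and $y=(1\otimes\xi)(Z_2-\frac12Z_1^2)$ if $l=1$.

Passing to the component of weight zero for $x\otimes1+1\otimes x$, we may assume that $[x,y]=0$. Let $Z^{(\lambda)}$ be the component of $Z$ of weight $\lambda$ for $\operatorname{ad}(x\otimes1)$. Then
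$$\big(lu\lambda-\operatorname{ad}(y\otimes1+1\otimes y)\big)Z^{(\lambda)}(u)=0.$$
For $\lambda\ne0$ and large $u$ this operator is invertible. Hence $x\otimes1$ commutes with $Z(u)$, and $x$ is a scalar by 4).

Since $Z_l^{21}=\pm Z_l$, it follows that $Z_l$ is a scalar. The condition $\det Z_{ab}=1$ gives $Z_l=0$, a contradiction.

So $Z=1$. By 4), every element of $C$ is then a scalar. Hence $W$ is irreducible and $R(u)$ is its Yangian R-matrix, which completes the proof. ∎

**Corollary 3.** In the setting of Theorem 7, let $h=\check R'(0)$ and $h_W=PR'(0)$. The open spin chains
$$H_n=\sum_{i<n}h^{i,i+1},\qquad H_n^W=\sum_{i<n}h_W^{i,i+1}$$
have the same eigenvalues. There is a positive operator $Q$ on $W$ such that
$$\operatorname{Tr}e^{-\beta H_n}=\operatorname{Tr}\big(Q^{\otimes n}e^{-\beta H_n^W}\big)$$
for all $n$ and all real $\beta$.

**Proof.** We have $\pi_n(H_n)=H_n^W$. Now use Lemma 3. ∎

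**Example 2.** Let $V=\mathbb C^m\otimes\mathbb C^k$. Let $\sigma$ permute the two factors $\mathbb C^m$ of $V\otimes V$ and leave the factors $\mathbb C^k$ in place. Then
$$\check R(u)=\frac{1+u\sigma}{1+u}$$
is a Hermitian solution of the form considered in [SK]. Here $\mathfrak g=\mathfrak{sl}(m)$, $W=\mathbb C^m$ and $Q=k\cdot1$.

**Remark.** We have not determined which operators $Q$ occur for a given $(W,c_2)$. This is a question about tensor functors to Hilbert spaces. Without the assumption of even type, step 1) of the last proof still twists $\check R(u)$ to a solution on a superspace with $R(\infty)=1$, but we have not identified that solution with a Yangian R-matrix. Positivity is essential in Section 2, so the method does not apply to unitary braidings at roots of unity.
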